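\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Failure of $W^{2,1}$ regularity on manifolds]{Failure of $W^{2,1}$ regularity and of rectifiability for optimal transport on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed manifold of dimension $n \geq 2$ we construct a smooth metric and smooth positive densities for which the optimal transport map is a homeomorphism, its derivative has a Cantor part, and its singular set does not have $\sigma$-finite $\mathcal{H}^{n-1}$ measure. We also prove a regularity theorem for continuous optimal maps on surfaces which shows that the example is optimal in that class.
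\end{abstract}
\maketitle

\section{Introduction}

Strictly convex solutions to the Monge-Amp\`ere equation
$$0 < \lambda \leq \det D^2u \leq \Lambda$$
have second derivatives in $L^{1+\epsilon}$, by work of De Philippis, Figalli and Savin (\cite{DF1}, \cite{DFS}). Mooney (\cite{M1}, \cite{M2}) proved that without strict convexity solutions are still in $W^{2,1}$, and that their singular sets have $\mathcal{H}^{n-1}$ measure zero.

Much of the interest in singular solutions comes from optimal transport. Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, let $c = d^2/2$, and let $f_0, f_1$ be smooth positive densities of equal mass. McCann \cite{Mc} showed that there is a unique optimal map $T$ from $f_0\vol$ to $f_1\vol$. It has the form $T = \exp(\nabla u)$, where $u$ is a semiconvex solution to an equation of Monge-Amp\`ere type. In particular $T \in BV$. When the condition of Ma, Trudinger and Wang \cite{MTW} fails, $T$ can be discontinuous (Loeper \cite{L}). The \emph{singular set} $\Sigma$ is the complement of the largest open set on which $T$ is a smooth local diffeomorphism. De Philippis and Figalli \cite{DF4} proved that $\Sigma$ has measure zero, and in \cite{DF3} they raised the problem of describing it more precisely.

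The natural guess is that $T$ is singular only where it tears the manifold along hypersurfaces. Then $\Sigma$ would be $(n-1)$-rectifiable, and $T$ would be in $SBV$, that is, its derivative would have no Cantor part. For continuous $T$ the second statement is the $W^{2,1}$ regularity of $u$. The known results point in this direction. The discontinuity set of $T$ is always countably rectifiable, and $W^{2,1+\epsilon}$ estimates hold under a condition of Ma-Trudinger-Wang type \cite{DF2}. For nonconvex domains in $\R^n$, where partial regularity is due to Figalli and Kim \cite{FK}, Chen, Li, Li, Liu and Wu \cite{CLLLW} recently proved that $\dim \Sigma \leq n-1$ for smooth data. McCann and Rakshit \cite{MR} bound the length of the discontinuity set for polygonal targets.

We show that both parts of the guess are false, on every closed manifold.

\begin{thm}\label{Main}
Let $M$ be a closed connected manifold of dimension $n \geq 2$, and let $\omega: (0,1) \to (0,\infty)$ be nondecreasing with $\log \omega(r)/\log r \to 0$ as $r \to 0$. There exist a $C^{\infty}$ metric $g$ and a positive density $f \in C^{\infty}(M)$ such that the optimal map $T$ from $f\vol$ to $\vol$ is a homeomorphism, $T(x) \notin \cut(x)$ for all $x$, and:
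\begin{enumerate}
\item The derivative of $T$ has a nonzero Cantor part. Thus $T \notin SBV$ and $u \notin W^{2,1}$.
\item The singular set $\Sigma$ is not $\sigma$-finite for the Hausdorff measure with gauge $r^{n-1}\omega(r)$. In particular, $\Sigma$ is not countably $(n-1)$-rectifiable.
\end{enumerate}
\end{thm}

Counterexamples to $W^{2,1}$ regularity were known for a rough right hand side that is allowed to vanish \cite{M3}, and for local solutions to the complex Monge-Amp\`ere equation \cite{WW}. In the examples of \cite{M1} and \cite{M2} a Cantor set of singular lines enters the domain through rough boundary data. In Theorem \ref{Main} there is no boundary, and all the data are smooth and nondegenerate. In this respect it is closer to the constructions of wild cut loci by Gluck and Singer \cite{GS} and of wild singular sets of minimal hypersurfaces by Simon \cite{S}.

Our second result says that on surfaces a map of this kind cannot be more singular. The gauge cannot be replaced by $r^{1+\epsilon}$, and the data cannot be taken real analytic.

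\begin{thm}\label{Surfaces}
Let $T$ be the optimal map between smooth positive densities on a closed Riemannian surface. Assume that $T$ is continuous on an open set $U$ and that $T(x) \notin \cut(x)$ for $x \in U$. Then the graph of $T$ over $U$ is a smooth surface, and $\Sigma \cap U$ has Hausdorff dimension at most $1$. If the metric and the densities are real analytic, then $\Sigma$ has locally finite length in $U$ and $T \in W^{1,1}_{loc}(U)$.
\end{thm}

We do not decide whether $\dim \Sigma \leq n-1$ holds for all optimal maps with $C^{\infty}$ data. Theorem \ref{Main} shows that no sharper bound in terms of Hausdorff measures is possible. The same construction shows that the dimension bound itself fails for metrics and densities with any finite number of derivatives (Remark \ref{Finite}).

The example is built in two stages. On a surface of revolution there are locally optimal maps of the form $(r,\theta) \mapsto (r,\theta + \Theta(r))$, and by solving an Abel equation we choose the metric so that $\Theta$ is not absolutely continuous. These maps are singular on a Cantor set of circles. They are not globally optimal, since their potentials are multivalued. The main step is to make the singular arcs end. In suitable coordinates on the graph the equation is elliptic, so one cannot expect to do this with an exact solution. Instead we cut off with an error that vanishes so quickly on the singular set that it can be absorbed into a smooth density.

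Section $2$ contains a criterion for optimality and formulas for geodesics on surfaces of revolution. In section $3$ we state the key proposition and deduce Theorem \ref{Main} from it. The key proposition is proved in section $4$, and Theorem \ref{Surfaces} in section $5$.

\section{Preliminaries}

We begin with a well known criterion for optimality (compare \cite{D}).

\begin{lem}\label{Criterion}
Let $u \in C^1(M)$ and assume that $T = \exp(\nabla u)$ is injective. Then $T$ is the optimal map from $\mu$ to $T_{\#}\mu$ for every finite measure $\mu \ll \vol$. Moreover, $\tau \mapsto \exp_x(\tau\nabla u(x))$ is the only minimizing geodesic from $x$ to $T(x)$.
\end{lem}
\begin{proof}
Fix $y$, let $v(y)$ be the minimum of $u + c(\cdot,y)$, and let $x$ be a point where it is attained. If $p$ is the initial velocity of a minimizing geodesic $[0,1] \to M$ from $x$ to $y$, then $-p$ is a supergradient of $c(\cdot,y)$ at $x$. Hence $p = \nabla u(x)$, and $x$ is the unique point with $T(x) = y$. We conclude that $c(x,y) \geq v(y) - u(x)$, with equality on the graph of $T$. Integrating against any transport plan gives optimality.
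\end{proof}

We will use twice the following consequence of the mean value theorem. If a function is smooth away from a closed set, and it tends to zero at this set together with all its derivatives, then its extension by zero is smooth.

Next we prescribe the time delay of geodesics on a surface of revolution. This is the classical inversion of Abel, Herglotz and Wiechert. We identify $\R^2$ with $\mathbb{C}$ and use polar coordinates $(r,\theta)$.

\begin{lem}\label{Abel}
Let $0 < \delta < 1/10$ and let $E$ be a smooth function supported in $[1-2\delta,1+2\delta]$. There is a function $A(r)$, equal to $1$ outside of $[1/2,1+2\delta]$, with
\begin{equation}\label{ABound}
\|A-1\|_{C^k} \leq C_k\,\delta^{1/2}\|E\|_{C^{k+1}},
\end{equation}
and a function $\beta(t)$ with $\beta' = E'/t$, with the following property. If $A > 0$, then for the metric $g = A^2dr^2 + r^2d\theta^2$, all $s \in \R$ and all $t,a,b \in [0.9,1.1]$ we have
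\begin{equation}\label{Exp}
\exp_X(\xi) = Y,
\end{equation}
where
\begin{equation}\label{XY}
X = e^{is}(t - ia), \quad \xi = iLe^{is}, \quad Y = e^{i(s+\beta(t))}(t+ib), \quad L = a + b + E(t).
\end{equation}
\end{lem}
\begin{proof}
Let $\Psi(t) = E'(t)/t$. For $r \geq 3/4$ set
$$A(r) - 1 = -\frac{1}{\pi}\int_0^{\infty}\Psi\big(\sqrt{r^2+z^2}\big)\,dz,$$
and for $r < 3/4$ multiply the right side by a fixed cutoff that vanishes for $r \leq 1/2$. The integrand is supported on a set of length $C\delta^{1/2}$, which gives (\ref{ABound}). Integrating in polar coordinates we find, for $t \geq 3/4$,
$$2\int_t^{\infty}\frac{(A-1)\,r\,dr}{\sqrt{r^2-t^2}} = -\frac{2}{\pi}\int_0^{\infty}\!\!\int_0^{\infty}\Psi\big(\sqrt{t^2+z^2+z'^2}\big)\,dz\,dz' = E(t).$$
Define
$$\beta(t) = 2\int_t^{\infty}\frac{(A-1)\,t\,dr}{r\sqrt{r^2-t^2}}.$$
Then $E - t\beta = 2\int_t^{\infty}(A-1)r^{-1}\sqrt{r^2-t^2}\,dr$ has derivative $-\beta$, so $E' = t\beta'$.

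The points $X$ and $Y$ lie in $\{r > 1+2\delta\}$, where $g$ is Euclidean. The unit speed geodesic from $X$ in the direction $ie^{is}$ satisfies $r^2\dot\theta = t$ and $A^2\dot r^2 = 1 - t^2/r^2$. It descends to $r = t$ and then returns. By the formulas above, when it reaches the radius $|Y|$ its length exceeds the Euclidean value $a+b$ by $E(t)$, and its polar angle exceeds the Euclidean value by $\beta(t)$.
\end{proof}

For such a metric write $F(x,p) = \exp_x(p)$, where $p$ is a covector in Cartesian coordinates. If $u$ is smooth and $T = F(x,Du)$, then
\begin{equation}\label{DT}
DT = F_p\,\big(D^2u + B(x,Du)\big), \qquad B = F_p^{-1}F_x.
\end{equation}
The matrix $B$ is symmetric, since it is the Hessian in $x$ of half the squared length of the geodesic, with the other endpoint held fixed. The Christoffel symbols of $g$ and its curvature $A'/(rA^3)$ are controlled by $\|A-1\|_{C^1}$. The Jacobi equation therefore shows that for any $P$, if $\|A-1\|_{C^1}$ is small depending on $P$, then $F_p$ and $F_x$ are close to the identity for $|p| \leq P$. In that case
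\begin{equation}\label{BBound}
\det F_p > 0 \quad \text{ and } \quad \tfrac{1}{2}I \leq B \leq \tfrac{3}{2}I \qquad \text{ for } |p| \leq P,
\end{equation}
and the Lipschitz constant of $B$ on this set is bounded in terms of $P$ and $\|A\|_{C^4}$.

\section{Statement of Key Proposition and Proof of Theorem \ref{Main}}

We work in the plane until the last two steps. There are two small parameters. We first fix $\delta$, and then take $\lambda$ small depending on $\delta$. Constants do not depend on $\lambda$, and $o(1)$ denotes a quantity that tends to zero uniformly as $\lambda \to 0$.

A set that is $\sigma$-finite for a gauge $h(r)$ is null for the gauge $h(r)/|\log r|$. After replacing $\omega$ by $\omega/|\log r|$, it is thus enough in part (2) of the theorem to show that $\Sigma$ has positive measure.

\vspace{3mm}
\textbf{Construction of $\rho$:}
Starting from $[0,1]$, at step $j \geq 1$ remove an open interval of length $4^{-j}$ from the middle of each remaining interval. After step $j$ there remain $2^j$ intervals of length less than $2^{-j}$. The limit $K_0$ is a Cantor set of measure $1/2$. Let $d_0 = \dist(\cdot,K_0)$, and choose smooth functions $0 \leq \eta_j \leq 1$ with
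$$\eta_j = 0 \text{ on } \{d_0 \leq 4^{-j}/8\}, \quad \eta_j = 1 \text{ on } \{d_0 \geq 4^{-j}/4\}, \quad |\eta_j^{(k)}| \leq C_k4^{jk}.$$
By the assumption on $\omega$ there are $r_j > 0$, tending to zero faster than any exponential in $j$, such that $\omega(r_j) \geq 2^{-j}$ for large $j$. Let
$$c_j = e^{-j^2} + 8^jr_j.$$
Fix a smooth even function $0 \leq \phi \leq 1$, supported in $(-3,3)$ and equal to $1$ on $[-2,2]$, and set
$$\rho_0(\tau) = \phi(\tau)\sum_{j \geq 1}c_j\eta_j(\tau) + (1-\phi(\tau))\tau^4.$$
Then $\rho_0$ is smooth and nonnegative, it vanishes exactly on $K_0$, and
\begin{equation}\label{RhoLower}
\rho_0 \geq e^{-j^2} \quad \text{ on } \{d_0 \geq 4^{-j}/4\}.
\end{equation}
Finally, let
$$\rho(t) = \lambda^4\rho_0\Big(\frac{t-1}{\lambda}\Big), \qquad K = 1 + \lambda K_0.$$
Note that $\rho = (t-1)^4$ for $|t-1| \geq 3\lambda$, and that $\rho$ is bounded in $C^4([0,2])$ independently of $\lambda$.

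\vspace{3mm}
\textbf{Construction of $g$:}
For $|t-1| \leq 1/4$ define positive functions $R$ and $a_0$ by
$$R(t)^2 = t^2 + a_0(t)^2 = 2 + 2\int_1^t\rho,$$
and let
$$E(t) = \phi\Big(\frac{2(t-1)}{\delta}\Big)\Big(\frac{2}{t} - 2a_0(t)\Big).$$
Since $a_0(1) = 1$ and $a_0'(1) = -1$, the second factor vanishes to second order at $t = 1$. Hence $\|E\|_{C^2}$ is bounded independently of $\delta$ and $\lambda$, and $\|E\|_{C^5} \leq C(\delta)$. Let $g$ be the metric from Lemma \ref{Abel}. By (\ref{ABound}) we can fix $\delta$ so that (\ref{BBound}) holds, with an absolute constant $P$ that is specified in the gluing step below. The Lipschitz constant of $B$ is then bounded independently of $\lambda$.

\vspace{3mm}
\textbf{The equations:}
Let $\ell = \lambda^{1/6} < \delta$ and
$$Q = \{|s| \leq \ell,\ |t-1| \leq \ell\}, \qquad Z = [-\lambda,\lambda] \times K.$$
We parametrize the graph of $T$ by $(s,t) \in Q$. The unknowns are two functions $w(s,t)$ and $a(s,t)$, where $w$ will be the potential. Given these, set
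$$L = \frac{w_s}{t-a_s}, \qquad b = L - a - E,$$
and define $X,\xi,Y$ by (\ref{XY}). We have
\begin{align*}
dX &= e^{is}\big[(dt + a\,ds) + i(t\,ds - da)\big], \\
dY &= e^{i(s+\beta)}\big[(dt - b\,d(s+\beta)) + i(t\,d(s+\beta) + db)\big].
\end{align*}
Thus $X$ and $Y$ pull back the area form to $J\,dt \wedge ds$ and $J_Y\,dt \wedge ds$, where
$$J = t + aa_t - a_s, \qquad J_Y = t + bb_t + (1 - bE'/t)b_s.$$
Furthermore,
\begin{equation}\label{dw}
dw = \xi \cdot dX + e\,dt, \qquad \text{ where } e = w_t + La_t.
\end{equation}
We would like to have $e = 0$ and $J_Y = J$. Differentiating $L(t-a_s) = w_s$ in $t$ gives $(t-a_s)L_t + L + L_sa_t = e_s$. Using this to eliminate $L_t$ from $b_t = L_t - a_t - E'$, we obtain
\begin{equation}\label{JDiff}
J_Y - J = \frac{b\,e_s}{t-a_s} + \Big(a + b + \frac{bL_s}{t-a_s}\Big)(\Phi - a_t),
\end{equation}
where
$$\Phi = \frac{a_s - \frac{bL}{t-a_s} - bE' + (1 - bE'/t)(L_s - a_s)}{a + b + \frac{bL_s}{t-a_s}}.$$
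So the system to solve is
\begin{equation}\label{System}
w_t = -L\Phi, \qquad a_t = \Phi.
\end{equation}
It has the rotationally symmetric solution
$$w_0 = 2s - \int_1^t\frac{2a_0'(\tau)}{\tau}\,d\tau, \qquad a = a_0(t),$$
for which $L = 2/t$, $b = a_0$, $e = 0$ and $J = J_Y = \rho$.

Write $(w,a) = (w_0,a_0) + V$ with $V = (V_1,V_2)$. Then (\ref{System}) takes the form
$$V_t = G[V] := G(\gamma(t),V,V_s,V_{ss}), \qquad \gamma = (t,a_0,E,E').$$
Here $\gamma = \gamma_* + o(1)$ on $Q$, where $\gamma_* = (1,1,0,0)$. The function $G = (G_1,G_2)$ is the right side of (\ref{System}) minus its value at $V = 0$. It is a fixed rational function, analytic near $(\gamma_*,0)$, and $G(\gamma,0) = 0$. If we start at $(\gamma_*,0)$ and vary only $w_{ss}$, then $\Phi = (w_{ss}-2)/(w_{ss}+2)$. Therefore
\begin{equation}\label{Sign}
\frac{\partial G_2}{\partial(\partial_s^2V_1)}(\gamma_*,0) = 1.
\end{equation}
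We also record that
\begin{equation}\label{JRho}
J = \rho + a_0'V_2 + a\,\partial_tV_2 - \partial_sV_2.
\end{equation}

The key proposition says that we can make $J$ positive for $|s| > \lambda$, with an error smaller than every power of $J$.

\begin{prop}\label{Key}
For small $\lambda$ there is a smooth function $V$ on $Q$, vanishing for $|s| \leq \lambda$, such that:
\begin{enumerate}
\item $\|V\|_{C^k(Q)} \leq C_k\lambda$ for all $k$,
\item $J \geq 0$, and $J$ vanishes exactly on $Z$,
\item $|V_t - G[V]| \leq C_kJ^k$ for all $k$.
\end{enumerate}
\end{prop}

We prove this in the next section. For the rest of this section $V$ is the function it provides. By (\ref{JRho}) we have $J \leq C\lambda^{2/3}$ and $|DJ| \leq C$.

Call a smooth function on $Q$ \emph{tame} if each of its derivatives is bounded by a constant times a power of $1/\lambda$. Call it \emph{negligible} if the function and each of its derivatives are bounded by $C_kJ^k$ for every $k$. All the functions on $Q$ introduced above are tame. Since $1/\lambda \leq CJ^{-3/2}$, negligible functions remain negligible when we differentiate them, multiply them by tame functions, or divide them by $J$. They are $o(1)$ in every $C^k$ norm.

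\begin{lem}\label{Negligible}
The functions $e$ and $J_Y - J$ are negligible.
\end{lem}
\begin{proof}
Let $H = V_t - G[V] = (w_t + L\Phi,\ a_t - \Phi)$. Fix a point of $Q$ where $J > 0$, and a square in $Q$ of side $J^m$ with a vertex at this point, where $m \geq 1$. On this square $|H| \leq C_kJ^k$, with $J$ evaluated at the vertex. Since $H$ is tame, interpolation gives
$$|D^qH| \leq C\big(J^{k-mq} + J^{m-C_q}\big)$$
at the vertex. Taking first $m$ and then $k$ large we see that $H$ is negligible. Now use $e = H_1 + LH_2$ and (\ref{JDiff}).
\end{proof}

We next turn the approximate solution into an exact local solution with a smooth density. Let $x_0 = X(0,1) = 1-i$, let $\Omega$ be the image under $X$ of the interior of $Q$, and let $S = X(Z)$.

\begin{lem}\label{Local}
For small $\lambda$ the map $X$ is injective, and
$$S \subset B_{C\lambda}(x_0) \subset B_{c\lambda^{5/6}}(x_0) \subset \Omega.$$
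Let $u_0 = w \circ X^{-1}$ and $T_0 = F(x,Du_0)$. Then:
\begin{enumerate}
\item $u_0 \in C^1(\Omega) \cap C^{\infty}(\Omega \setminus S)$, and $Du_0 = 2i + o(1)$.
\item $T_0$ is locally injective, and $S$ and $T_0(S)$ have measure zero.
\item $\det DT_0$ extends from $\Omega \setminus S$ to a smooth positive function on $\Omega$.
\item $D^2u_0 + B(x,Du_0) > 0$ in $\Omega \setminus S$.
\end{enumerate}
\end{lem}
\begin{proof}
The polar coordinates of $X$ are
$$r = \sqrt{t^2+a^2}, \qquad \theta = s - \arctan(a/t).$$
Both $\theta_s$ and $\theta_t$ equal $1 + o(1)$, so the level sets of $\theta$ in $Q$ are connected curves parametrized by $t$. Along them
\begin{equation}\label{Monotone}
\frac{dr}{dt} = \frac{J}{r\theta_s} \geq 0,
\end{equation}
with equality only when $t \in K$. Since $K$ contains no interval, $r$ is strictly increasing on these curves and $X$ is injective. In particular $\Omega$ is open. The curves with $|\theta + \pi/4| \leq \ell/4$ reach the lines $t = 1 \pm \ell/2$, and there $\pm(r - \sqrt{2}) \geq c\ell^5 - C\lambda$. This gives the last inclusion. The first one holds because $|DX| \leq C$.

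The function $u_0$ is continuous, and it is smooth away from $S$. By Lemma \ref{Negligible} and Cramer's rule we can rewrite (\ref{dw}) as
$$dw = \hat\xi \cdot dX \quad \text{ on } Q,$$
where $\hat\xi - \xi$ is negligible. Let $p = \hat\xi \circ X^{-1}$, which is continuous and equals $2i + o(1)$. By (\ref{Monotone}) and a change of variable, the increment of $u_0$ along a radial segment is the line integral of $p$. The same holds along arcs of circles $\{r = const.\}$ that avoid $S$. The radii of points of $S$ form the nowhere dense set $R(K)$, so by continuity it holds along all such arcs. Hence $u_0 \in C^1$ and $Du_0 = p$, which is (1).

Let $\hat Y = F(X,\hat\xi) = T_0 \circ X$. Near $(x_0,2i)$ the map $F$ is given explicitly by (\ref{Exp}), so its derivatives are bounded by powers of $1/\lambda$. It follows that $\hat Y - Y$ is negligible. By Lemma \ref{Negligible}, the Jacobian of $\hat Y$ is $J(1 + \hat e)$ with $\hat e$ negligible, and $|\hat e| \leq 1/2$ for small $\lambda$. The polar angle of $\hat Y$ has $s$-derivative $1+o(1)$, so the argument that we used for $X$ shows that $\hat Y$ is locally injective. The sets $S$ and $T_0(S)$ consist of critical values of $X$ and $\hat Y$. This proves (2).

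Away from $S$ we have $\det DT_0 = 1 + \hat e \circ X^{-1}$. By the chain rule, every derivative of $\hat e \circ X^{-1}$ is a negligible function composed with $X^{-1}$, so it tends to zero at $S$. This proves (3).

By (3), (\ref{DT}) and (\ref{BBound}), the symmetric matrix $D^2u_0 + B$ has positive determinant on the connected set $\Omega \setminus S$. To prove (4) it suffices to find one point and one direction in which it is positive. Where $|s| < \lambda$ we have $r = R(t)$ and $\partial_ru_0 = -2a_0/(tR)$. Since $R' = \rho/R$, it follows that $\partial_r^2u_0 = (4 + o(1))/\rho$, which tends to $+\infty$ as $t$ approaches $K$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Main}}]
\textbf{Step 1: Gluing.} Let $r_0 = \lambda^{9/10}$, with all balls centered at $x_0$. Then $S \subset B_{r_0/2}$ and $B_{4r_0} \subset \Omega$. Let $l$ be the tangent plane to $u_0$ at $x_0$, so that $l(x_0) = 0$ and $|Dl| = 2$. Fix a smooth convex function $\Lambda$ on $[0,\infty)$ such that $\Lambda = 0$ on $[0,1]$, $\Lambda' \leq 4$, and $\Lambda'(z)/z$ is nondecreasing on $(0,3]$ and equal to $1$ on $[2,3]$. Set
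$$q = r_0\Lambda\Big(\frac{|x-x_0|}{r_0}\Big), \qquad u_1 = l + q + \phi\Big(\frac{|x-x_0|}{r_0}\Big)(u_0 - l).$$
Then $u_1 = u_0$ in $B_{r_0}$, and $|Du_1| \leq 7$ everywhere. In $B_{2r_0} \setminus S$ we have $u_1 = u_0 + q$ and $D^2q \geq \frac{|Dq|}{2r_0}I$, so
$$D^2u_1 + B(x,Du_1) \geq D^2u_0 + B(x,Du_0) + \Big(\frac{1}{2r_0} - C\Big)|Dq|\,I > 0.$$
In $B_{3r_0} \setminus B_{2r_0}$ we have $D^2q = I/r_0$, $D^2u_0 \geq -\frac{3}{2}I$ and $D(u_0 - l) = o(1)$. Hence
$$D^2u_1 \geq \Big(\frac{1-o(1)}{r_0} - \frac{3}{2}\Big)I > 0$$
there. Outside of $B_{3r_0}$ the function $u_1 = l + q$ is convex. Now let
$$u = \phi\Big(\frac{|x-x_0|}{R_0}\Big)u_1.$$
If $R_0$ is a large absolute constant, then $D^2u \geq -\frac{1}{4}I$ outside of $B_{3r_0}$. Moreover $|Du|$ is bounded by an absolute constant, and this is the constant $P$ used to fix $\delta$. By (\ref{BBound}),
$$D^2u + B(x,Du) > 0 \quad \text{ in } \R^2 \setminus S.$$

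It follows from this and Lemma \ref{Local} that $T = F(x,Du)$ is a local homeomorphism of $\R^2$, and a local diffeomorphism away from $S$. It is the identity outside a compact set, so it is a covering map and hence a homeomorphism. Let $f$ be its Jacobian with respect to $g$. The metric is Euclidean near $S$ and $T(S)$, so by Lemma \ref{Local} the function $f$ extends to a smooth positive function on $\R^2$. Since $S$ and $T(S)$ are null sets, $T$ pushes $f\vol$ forward to $\vol$.

\textbf{Step 2: Passing to $M$.} Let $\mathbb{D}$ be a closed disc whose interior contains the support of $u$ and all the geodesic segments from $x$ to $T(x)$ with $x$ in this support. Let $N$ be a point if $n = 2$, and the round sphere $S^{n-2}$ if $n \geq 3$. The product $\mathbb{D} \times N$ embeds in $\R^n$, and hence in $M$. Extend the product metric to a smooth metric on $M$. Regard $u$ and $f$ as functions on $\mathbb{D} \times N$, and extend them by $0$ and $1$. Then $\exp(\nabla u)$ equals $T \times \mathrm{id}$ on $\mathbb{D} \times N$ and the identity elsewhere. We continue to call it $T$.

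By Lemma \ref{Criterion}, this homeomorphism is the optimal map from $f\vol$ to $\vol$, and the minimizing geodesic from $x$ to $T(x)$ is unique. Its endpoints are not conjugate, by (\ref{BBound}). Thus $T(x) \notin \cut(x)$.

\textbf{Step 3: The singularities.} From now on $\lambda$ is fixed. Where $|s| \leq \lambda$ we have $V = 0$, and the planar map is the shear
$$T(R(t),\theta) = (R(t),\theta + \Theta(t)), \qquad \Theta = \beta + 2\arctan(a_0/t),$$
with $\Theta'$ close to $-2$. Since $R' = \rho/R$ vanishes on $K$, the map $T$ is not Lipschitz near any point of $S$. So $\Sigma = S \times N$.

The formula holds in particular on the rectangle
$$R(1) \leq r \leq R(1+\lambda), \qquad \lambda/2 \leq \theta + \pi/4 \leq \lambda.$$
The function $\Theta \circ R^{-1}$ maps the null set $R(K)$ onto the set $\Theta(K)$, which has positive measure. Hence $T$ is not absolutely continuous on any radial segment that crosses the rectangle, and $T \notin W^{1,1}$. As $T$ is continuous and in $BV$, the singular part of its derivative is a Cantor part. This proves (1).

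In suitable smooth coordinates $\Sigma$ contains the product of $R(K)$ with an $(n-1)$-dimensional cube. Let $\mu$ be the image under $R$ of Lebesgue measure on $K$. On each interval removed in the first $j$ steps of the construction of $K_0$, we have $\eta_j = 1$ on a set of length at least $4^{-j}/2$. The corresponding gap of $R(K)$ therefore has length at least
$$\epsilon_j = c\lambda^5c_j4^{-j} \geq c\lambda^52^jr_j.$$
It follows that an interval shorter than $\epsilon_j$ has $\mu$ measure at most $2^{-j}$. Given a constant $C$ and a small $r$, let $j$ be the largest index with $\epsilon_j > Cr$. Then $r \geq \epsilon_{j+1}/C \geq r_{j+1}$, so intervals of length $Cr$ have $\mu$ measure at most $2\omega(r)$. The product of $\mu$ with Lebesgue measure on the cube thus gives mass at most $C'r^{n-1}\omega(r)$ to sets of diameter $r$. By the mass distribution principle, $\Sigma$ has positive measure for this gauge. This proves (2).
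\end{proof}

\begin{rem}
The parameter $\delta$ can be taken arbitrarily small while $\mathbb{D}$ stays fixed. On a large flat two-torus we thus obtain examples whose metric is arbitrarily close to the flat one in $C^1$ and has arbitrarily small curvature.
\end{rem}

\section{Ending the Singular Arcs}

In this section we prove Proposition \ref{Key}. By (\ref{Sign}) and (\ref{JRho}), we can make $J$ positive by adding to $w$ a flat convex function of $s$ and then solving the equation in the $t$ direction. This Cauchy problem is ill posed. However, on a very thin strip a truncated Picard iteration solves it with an exponentially small error, as is familiar from the theory of Gevrey classes. We cover $K$ by such strips, taking them thinner as $|s|$ decreases to $\lambda$, and restart the iteration in each gap between them. The error caused by restarting is harmless, because in the gaps $\rho$ is much larger than the perturbation.

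For $|s| > \lambda$ let
$$\sigma = |s| - \lambda \in (0,\ell), \qquad \chi(s) = e^{-1/\sigma}.$$
Taking $\lambda$ small makes $\sigma$ as small as we like. Since $\lambda \geq \sigma^6$, each derivative of $\gamma$ is bounded by a power of $1/\sigma$.

Fix $\psi \geq 0$ supported in $[1/2,2]$ with
$$\sum_{j \in \mathbb{Z}}\psi(2^j\sigma) = 1, \qquad |\psi^{(k)}| \leq C^{k+1}(k!)^2,$$
and let $\psi_j(s) = \psi(2^j\sigma)$. At a given $s$, only the indices with
\begin{equation}\label{Active}
\frac{1}{2\sigma} \leq 2^j \leq \frac{2}{\sigma}
\end{equation}
play a role. Let $d(t) = d_0((t-1)/\lambda)$ and $\zeta_j(t) = 1 - \eta_{9j}((t-1)/\lambda)$. The function $\zeta_j$ has compact support in $\{d < 4^{-9j}/2\}$, and the components of this open set have length at most $2^{1-9j}$. On a component with left endpoint $t_*$, set
$$(I_jh)(s,t) = \zeta_j(t)\int_{t_*}^th(s,\tau)\,d\tau,$$
and let $I_jh = 0$ elsewhere. Define
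$$\mathcal{I}h = \sum_j\psi_j\,I_jh.$$
We say that $(s,t)$ is in the \emph{core} if $d(t) < 4^{-9j}/8$ for all $j$ satisfying (\ref{Active}). In the core we have
\begin{equation}\label{RightInverse}
\partial_t\,\mathcal{I}h = h.
\end{equation}
Outside the core, (\ref{RhoLower}) gives
\begin{equation}\label{OffCore}
\rho \geq \lambda^4e^{-C|\log\sigma|^2} \geq e^{-\sigma^{-1/2}}.
\end{equation}

Define the iterates
$$V^{-1} = 0, \qquad V^{m+1} = (\chi,0) + \mathcal{I}\,G[V^m],$$
so that $V^0 = (\chi,0)$. The iteration is local in $s$, and we use $V^m$ only where $m \leq 4/\sigma$. For a \emph{fixed} $s$ and $\kappa > 0$, let
$$\|h\|_{\kappa} = \sum_{k \geq 0}\frac{\kappa^k}{(k!)^2}\sup_{|t-1| \leq \ell}|\partial_s^kh(s,t)|.$$

\begin{lem}\label{Picard}
For $0 \leq m \leq 4/\sigma$ the iterate $V^m$ is well defined, and
$$\|V^m - V^{m-1}\|_{\sigma^2/2} \leq C_0(C_0\sigma)^m\chi.$$
\end{lem}
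\begin{proof}
Let $\kappa_m = \sigma^2(1 - m\sigma/8) \in [\sigma^2/2,\sigma^2]$. We use four estimates.

First, by the Leibniz rule $\|h_1h_2\|_{\kappa} \leq \|h_1\|_{\kappa}\|h_2\|_{\kappa}$. Expanding $G$ in a power series, whose coefficients do not depend on $s$, we obtain
$$\|G(\gamma,W) - G(\gamma,W')\|_{\kappa} \leq C\|W - W'\|_{\kappa} \quad \text{ if } \|W\|_{\kappa},\|W'\|_{\kappa} \leq c.$$

Second, $\kappa_{m+1}/\kappa_m \leq 1 - \sigma/8$, so
$$\|h_{ss}\|_{\kappa_{m+1}} \leq \kappa_m^{-2}\sup_k\big[(k+2)^4(1-\sigma/8)^k\big]\,\|h\|_{\kappa_m} \leq C\sigma^{-8}\|h\|_{\kappa_m}.$$
The same bound holds for $h_s$ and $h$.

Third, for $\kappa \leq \sigma^2$ and $j$ as in (\ref{Active}), we have $\|\psi_j\|_{\kappa} \leq C$. Since $I_j$ commutes with $\partial_s$ and integrates over intervals of length at most $C\sigma^9$,
$$\|\mathcal{I}h\|_{\kappa} \leq C\sigma^9\|h\|_{\kappa}.$$

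Fourth, $\chi$ extends holomorphically to the disc of radius $\sigma^2$ about $s$, where it is bounded by $C\chi(s)$. By the Cauchy estimates, $\|V^0\|_{\kappa_0} \leq C\chi$.

Assume inductively that $\|V^k - V^{k-1}\|_{\kappa_k} \leq C_0(C_0\sigma)^k\chi$ for $0 \leq k \leq m$. Then $V^m$ and $V^{m-1}$, together with their first two derivatives in $s$, have norm at most $C\sigma^{-8}\chi \leq c$ with respect to $\kappa_{m+1}$. So $V^{m+1}$ is defined, and the first three estimates give
$$\|V^{m+1} - V^m\|_{\kappa_{m+1}} \leq C\sigma^9\sigma^{-8}\|V^m - V^{m-1}\|_{\kappa_m},$$
with $C$ independent of $m$ and $C_0$. This completes the induction.
\end{proof}

\begin{lem}\label{AllDerivatives}
For all $p,q \geq 0$ there is a constant $C_{p,q}$ such that
$$|\partial_s^p\partial_t^qV^m| \leq C_{p,q}\,\sigma^{-C_{p,q}}\chi \quad \text{ for } m \leq 4/\sigma.$$
\end{lem}
\begin{proof}
For $q = 0$ this follows from Lemma \ref{Picard}. Assume that it holds for all $p$ and $m$, with up to $q$ derivatives in $t$. We have
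$$\partial_tV^m = \sum_j\psi_j\Big(\zeta_j\,G[V^{m-1}] + \zeta_j'\int_{t_*}^tG[V^{m-1}]\,d\tau\Big).$$
Apply $\partial_s^p\partial_t^q$ to this identity. The derivatives of $\psi_j$, $\zeta_j$ and $\gamma$ are bounded by powers of $1/\sigma$. Since $G(\gamma,0) = 0$, each term is bounded by such a power times a nonempty product of derivatives of $V^{m-1}$, of order at most $q$ in $t$. This gives the estimate for $q+1$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{Key}}]
Let $m_j = 2^j$. Set
$$V = \sum_j\psi_jV^{m_j} \quad \text{ for } |s| > \lambda, \qquad V = 0 \quad \text{ for } |s| \leq \lambda.$$
By Lemma \ref{AllDerivatives}, each derivative of $V$ is bounded by $C\sigma^{-C}\chi \leq C\sigma^6$. So $V$ is smooth and (1) holds. For $|s| \leq \lambda$ we have $J = \rho$ and the equation is satisfied exactly. It remains to show that for $|s| > \lambda$ we have $J > 0$ and (3) holds.

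\textbf{Case 1:} The point $(s,t)$ is outside the core. By Lemma \ref{AllDerivatives} and (\ref{JRho}),
$$|J - \rho| + |V_t - G[V]| \leq C\sigma^{-C}e^{-1/\sigma}.$$
By (\ref{OffCore}) we get $J \geq \frac{1}{2}e^{-\sigma^{-1/2}}$, and (3) follows.

\textbf{Case 2:} The point $(s,t)$ is in the core. By (\ref{RightInverse}),
$$V_t - G[V] = \sum_j\psi_j\big(G[V^{m_j-1}] - G[V]\big).$$
All the indices $m_j$ that occur are at least $1/(2\sigma)$. Lemma \ref{Picard} therefore gives $\|V - V^{m_j-1}\|_{\sigma^2/2} \leq C(C_0\sigma)^{1/(2\sigma)}\chi$, and so
\begin{equation}\label{CoreError}
|V_t - G[V]| \leq C\sigma^{-4}(C_0\sigma)^{1/(2\sigma)}\chi \leq C_k\chi^k \quad \text{ for all } k.
\end{equation}
Lemma \ref{Picard} also gives $\|V - (\chi,0)\|_{\sigma^2/2} \leq C\sigma\chi$. Since $|\chi'| = \sigma^{-2}\chi$ and $\chi'' = (\sigma^{-4} - 2\sigma^{-3})\chi$, this implies
$$|\partial_s^2V_1 - \sigma^{-4}\chi| + |\partial_s^2V_2| + |V_s| + |V| \leq C\sigma^{-3}\chi.$$
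By (\ref{Sign}) and (\ref{CoreError}) we conclude that $\partial_tV_2 = (1+o(1))\sigma^{-4}\chi$. Then (\ref{JRho}) gives
$$J = \rho + (1+o(1))\sigma^{-4}\chi \geq \chi,$$
and (3) follows from (\ref{CoreError}).
\end{proof}

\begin{rem}\label{Finite}
Fix an integer $k \geq 6$ and take $c_j = e^{-j^2} + 4^{-(k+1)j}$ instead. Then $\rho$, $\gamma$ and $g$ are $C^k$. Lemma \ref{Picard} uses no derivatives in $t$, and Lemma \ref{AllDerivatives} holds for $q \leq k+1$. The interpolation in Lemma \ref{Negligible} then controls $k-1$ derivatives of $H$, and the rest of the proof gives $f \in C^{k-2}$. In Step 3 we now have $\epsilon_j \geq c\lambda^54^{-(k+2)j}$, so that
$$\dim\Sigma \geq n - 1 + \frac{1}{2k+4}.$$
\end{rem}

\section{Optimality of Theorem \ref{Main}}

In this section we prove Theorem \ref{Surfaces}. Following McCann, Pass and Warren \cite{MPW}, we write the graph of $T$ as a Lipschitz graph over the diagonal. As observed by Kim, McCann and Warren \cite{KMW}, the graph is a special Lagrangian submanifold for a metric of split signature. In two dimensions the corresponding equations are a perturbation of the Cauchy-Riemann system, and they stay elliptic where the graph becomes vertical.

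We use the following facts from \cite{Mc}. The potential $u$ is Lipschitz and semiconvex. For almost every $x$, the function $u + c(\cdot,T(x))$ attains its minimum at $x$. For almost every $y$, the function $u + c(\cdot,y)$ has only one minimum point. By continuity the first minimality property holds for every $x \in U$, and $u \in C^1(U)$ with $Du(x) = -c_x(x,T(x))$.

\begin{proof}[\textbf{Proof of Theorem \ref{Surfaces}}]
Take coordinates $x$ and $y$ centered at a point of $U$ and at its image, and let $f_0(x)$ and $f_1(y)$ denote the densities in these coordinates. The cost is smooth near $(0,0)$ and $c_{xy}$ is invertible. After a linear change of $y$ we have $-c_{xy}(0,0) = I$. After dilating $x$ and $y$ by reciprocal factors we also have $f_0(0) = f_1(0)$.

Two points $(x,y)$ and $(x',y')$ of the graph satisfy
\begin{equation}\label{CMon}
c(x,y) + c(x',y') \leq c(x,y') + c(x',y).
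\end{equation}
Near the origin this gives $(x-x')\cdot(y-y') \geq -\frac{1}{2}|x-x'||y-y'|$. Hence $z = (x+y)/2$ is injective on the graph, and $(x-y)/2$ is a $2$-Lipschitz function $\varphi$ of $z$. Because $T$ is continuous, invariance of domain shows that $z$ ranges over a full neighborhood of $0$. This is where continuity is essential. The graph is thus parametrized by
$$x(z) = z + \varphi(z), \qquad y(z) = z - \varphi(z).$$

We derive two equations for $\varphi$. The form $c_{x_i}dx_i = -d(u(x(z)))$ is closed, so
\begin{equation}\label{Lagrangian}
\sum_{i,j}c_{x_iy_j}\,dx_i \wedge dy_j = 0 \quad \text{ a.e.}
\end{equation}
The map $x(z)$ is injective, and almost every value of $y(z)$ is taken only once. For a compact set $W$, the $f_0$-measure of $x(W)$ equals the $f_1$-measure of $y(W)$. The area formula then gives $f_0|\det Dx| = f_1|\det Dy|$ almost everywhere. By (\ref{CMon}), the matrix $Dx^T(-c_{xy})Dy$ has a nonnegative quadratic form, and hence a nonnegative determinant. So $\det Dx\,\det Dy \geq 0$, and
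\begin{equation}\label{Special}
f_0(x)\det Dx = f_1(y)\det Dy \quad \text{ a.e.}
\end{equation}

With coefficients frozen at the origin, (\ref{Lagrangian}) and (\ref{Special}) say that $\curl\varphi = 0$ and $\dv\varphi = 0$. They can therefore be written as
\begin{equation}\label{CR}
(\dv\varphi,\curl\varphi) = H(z,\varphi,D\varphi),
\end{equation}
where $H$ is smooth and $H(0,0,\cdot) = 0$. Recall that $|D\varphi| \leq 2$. Given $\epsilon > 0$, in a small ball the difference quotients $\varphi_h$ of $\varphi$ satisfy
$$|\dv\varphi_h| + |\curl\varphi_h| \leq \epsilon|D\varphi_h| + C.$$
Apply the Calder\'on-Zygmund inequality in $L^4$ to the product of $\varphi_h$ with a cutoff, and absorb the term with $\epsilon$. We obtain $\varphi \in W^{2,4} \subset C^{1,1/2}$ near $0$. The system (\ref{CR}) is elliptic there, so $\varphi$ is smooth by Schauder theory. It is real analytic if the data are (see \cite{Mo}).

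By (\ref{Special}), $T$ is a smooth local diffeomorphism near $x(z)$ whenever $\det Dx(z) \neq 0$. So $\Sigma$ is locally contained in the set of critical values of the smooth map $x(z)$. By Federer's form of Sard's theorem (\cite[3.4.3]{Fe}), the critical values of a $C^k$ map of the plane have $\mathcal{H}^{1+1/k}$ measure zero. Hence $\dim(\Sigma \cap U) \leq 1$.

In the analytic case $\det Dx$ is analytic, and it does not vanish identically because $x(z)$ is injective. Its zero set has locally finite length, and so does $\Sigma$. The singular part of the derivative of $T$ is concentrated on $\Sigma$. It has no jump part since $T$ is continuous. It has no Cantor part either, since a Cantor part vanishes on sets of finite length (\cite[Proposition 3.92]{AFP}). We conclude that $T \in W^{1,1}_{loc}(U)$.
\end{proof}

\end{document}
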